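\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{rem}[Def]{Remark}
\theoremstyle{plain}
\newtheorem{prop}[Def]{Proposition}
\newtheorem{thm}[Def]{Theorem}
\newtheorem{lem}[Def]{Lemma}
\newtheorem{cor}[Def]{Corollary}
\newtheorem*{qu}{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\pp}{\mathbb P}
\newcommand{\KK}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
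\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\Tr}{Tr}

\title{Linear degree bounds for Hilbert's four-square theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Hilbert, every nonnegative ternary form is a sum of four squares of rational functions. For a form of degree $d$, his proof produces functions whose degree is quadratic in $d$. We show that degree $O(d)$ suffices. Neither the number of squares nor the order of growth can be lowered. The same bound holds on every real algebraic surface. We also prove that two isometric quadratic forms of given rank over $\R(x,y)$ are related by an isometry whose degree is linear in the degree of their coefficients. The main geometric step, obtained by deforming conic bundles, is that a quaternion algebra over $\C(x,y)$ ramified along a curve of degree $d$ has a presentation of degree $O(d)$.
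\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this article is the size of the rational functions needed to write a nonnegative polynomial in two variables as a sum of squares. In 1893, Hilbert \cite{Hil93} showed that a nonnegative ternary form of degree $d\geq4$ becomes a sum of three squares after multiplication by a suitable nonnegative form of degree $d-4$. By iteration, the form is a sum of four squares of rational functions, see also \cite{Lan06}, and the degree of these functions is quadratic in $d$. Artin \cite{Art27} solved Hilbert's 17th problem by extending the existence of a representation to any number $n$ of variables, and Pfister \cite{Pfi67} proved that $2^n$ squares are enough. For $n=2$, Cassels, Ellison and Pfister \cite{CEP71} showed that three squares do not suffice.

The degrees are much less understood than the number of squares. For arbitrary $n$, Lombardi, Perrucci and Roy \cite{LPR20} bound them by a tower of exponentials. For ternary forms, Blekherman, Smith and Velasco \cite{BSV19} gave examples in which the degree of the denominator has to grow linearly with $d$. The first improvement of Hilbert's upper bound is due to Blekherman, Sinn, Smith and Velasco \cite{BSSV24}, who also treat del Pezzo surfaces and many ruled surfaces. Their bounds put no restriction on the number of squares, and they are still quadratic. Here we close the gap between linear and quadratic growth, while keeping the optimal number of squares.

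\begin{thm}\label{thm:four}
There is an absolute constant $c$ with the following property. For every nonnegative form $f\in\R[x_0,x_1,x_2]$ of degree $d$, there are real forms $p_1,\ldots,p_4$ and a real form $q\neq0$ of degree at most $cd$ such that
\[ q^2f=p_1^2+p_2^2+p_3^2+p_4^2 . \]
\end{thm}

The plane can be replaced by a surface of any birational type.

\begin{thm}\label{thm:surf}
Let $X\subset\A^N$ be an integral affine surface over $\R$ with a smooth real point. There is a constant $c(X)$ with the following property. If a polynomial $f$ of degree at most $d$, where $d\geq1$, is nonnegative on $X(\R)$, then
\[ q^2f=p_1^2+p_2^2+p_3^2+p_4^2\quad\text{on }X \]
for some real polynomials $p_1,\ldots,p_4,q$ of degree at most $c(X)d$, with $q$ not identically zero on $X$.
\end{thm}

A nonzero element $f$ of a field is a sum of four squares exactly when the quadratic forms $\langle1,1,1,1\rangle$ and $\langle f,f,f,f\rangle$ are isometric. This suggests asking for degree bounds for arbitrary isometries.

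\begin{Def}
The \emph{degree} of a rational function in $\C(x,y)$, written in lowest terms, is the maximum of the total degrees of its numerator and its denominator. The degree of a matrix is the largest degree of an entry.
\end{Def}

Prestel \cite{Pre87} showed that the degree of a smallest zero of an isotropic quadratic form over $\R(x,y)$ cannot be bounded in terms of the rank and the degree of the form. Isometries turn out to behave very differently.

\begin{thm}\label{thm:isom}
For every $n$ there is a constant $c(n)$ with the following property. Let $A$ and $B$ be invertible symmetric $n\times n$ matrices over $\R(x,y)$ of degree at most $d$, where $d\geq1$. If the equation $P^{T}AP=B$ has a solution $P$ over $\R(x,y)$, then it has one of degree at most $c(n)d$.
\end{thm}

This yields certificates of nonnegativity on semialgebraic subsets of the plane.

\begin{cor}\label{cor:pos}
Let $f,g_1,\ldots,g_s\in\R[x,y]$ be nonzero of degree at most $d$, where $d\geq1$. If $f\geq0$ on the set $\{g_1>0,\ldots,g_s>0\}\subset\R^2$, then
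\[ f=\sum_{J\subset\{1,\ldots,s\}}\sigma_J\prod_{j\in J}g_j, \]
where each $\sigma_J$ is a sum of four squares of rational functions of degree at most $c'(s)d$, and $c'(s)$ depends only on $s$.
\end{cor}

All of these results rest on a statement over the complex numbers. A Brauer class of order two over $\C(x,y)$ is the class of a quaternion algebra $(a,b)$, see \cite{Art82} or, for classes of any order, de Jong's period-index theorem \cite{dJ04}. We bound $a$ and $b$ in terms of the ramification curve.

\begin{thm}\label{thm:symbol}
There is an absolute constant $c_0$ with the following property. Let $U\subset\A^2_\C$ be the complement of the zero set of a nonzero polynomial of degree at most $d$, where $d\geq1$. Then every class in $\Br(U)[2]$ is equal in $\Br(\C(x,y))$ to $(a,b)$ for some nonzero $a,b\in\C[x,y]$ of degree at most $c_0d$.
\end{thm}

Our proof of Theorem \ref{thm:symbol} uses an idea from \cite{dJ04}: an elementary transformation removes the obstructions to deforming a bundle. We carry out a single such transformation, in the form of one of Kneser's neighbouring lattices \cite{Kne57}, and obtain uniform bounds by pulling it back along endomorphisms of $\pp^2$. To pass from $\C$ to $\R$ we use corestriction and equivariant cohomology, which also play a central role in Benoist's work on real surfaces \cite{Ben19}. The bookkeeping of degrees is done in a subfield of an ultrapower, in the tradition of \cite{DS84}; subfields of this kind appear in the theory of globally valued fields \cite{BDHS24}. For this reason we obtain no numerical values for the constants in Theorems \ref{thm:four}, \ref{thm:surf} and \ref{thm:isom}.

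Section \ref{sec:pre} collects the facts on quadratic forms and Brauer groups that we use. In Section \ref{sec:conics} we show that a conic over $\C(x,y)$ with a rational point has one of linear degree. Section \ref{sec:bundles} contains the construction of conic bundles and the proof of Theorem \ref{thm:symbol}. In Section \ref{sec:orderings} we combine these two results to compare the orderings of a field of functions of linear degree with those of $\R(x,y)$. Theorems \ref{thm:four}, \ref{thm:surf} and \ref{thm:isom} and Corollary \ref{cor:pos} are deduced in Section \ref{sec:proofs}.

\section{Preliminaries and notation}\label{sec:pre}

We put $K=\R(x,y)$ and $K_\C=\C(x,y)$, and identify $\A^2$ with the chart $x_0\neq0$ of $\pp^2$. All fields have characteristic zero, and quadratic forms over fields are nondegenerate. We write $\pf{a_1,\ldots,a_n}$ for the Pfister form $\langle1,a_1\rangle\otimes\cdots\otimes\langle1,a_n\rangle$. The symbol $(a,b)$ denotes both a quaternion algebra and its Brauer class. The conic defined by $\langle u_1,u_2,u_3\rangle$ has class $(-u_1u_2,-u_2u_3)$, which vanishes if and only if the conic has a rational point.

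A field is $C_2$ if every form of degree $\delta$ in more than $\delta^2$ variables has a nontrivial zero. Finite extensions of $C_2$ fields are $C_2$ \cite[Ch.~5]{Pfi95}. We need the following facts about a field $F$.

\begin{itemize}
\item[(Q1)] If $F$ is $C_2$, then every sum of quaternion classes in $\Br(F)$ is a quaternion class. This follows from Albert's theorem \cite[Ch.~III, \S4]{Lam05}, because all forms of rank six are isotropic.
\item[(Q2)] If $\pf{f_1,f_2,f_3}$ is anisotropic over $F$ and isotropic over $F(i)$, then it is isometric to $\pf{1,g_1,g_2}$ for some $g_1,g_2\in F^\times$ \cite[Ch.~VII, \S3 and Ch.~X, \S1]{Lam05}.
\item[(Q3)] Let $F$ be formally real and let $F(i)$ be $C_2$. Then the ideal $I^3F$ of the Witt ring is torsion-free \cite[\S35]{EKM08}. By a theorem of Elman and Lam \cite{EL74}, quadratic forms over $F$ are therefore classified by rank, determinant, Hasse invariant and the signatures at all orderings. In particular, every totally positive element of $F$ is a sum of four squares, as was first shown by Pfister \cite{Pfi67}.
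\item[(Q4)] Let $L/F$ be a finite extension and $g\in L^\times$. The signature of the trace form $\Tr_{L/F}\langle g\rangle$ at an ordering of $F$ is the sum of the signs of $g$ at all extensions of this ordering to $L$ \cite[Ch.~3, \S4]{Sch85}.
\item[(Q5)] Let $-1$ be a nonsquare in $F$ and let $H$ be a quaternion algebra over $F(i)$. The corestriction of its class is represented by the algebra $\cores H$ of fixed points of the semilinear switch on $\overline H\otimes_{F(i)}H$. This algebra has degree four and exponent at most two, so it is a tensor product of two quaternion algebras over $F$ \cite[\S3.B and \S16.A]{KMRT98}.
\end{itemize}

Cohomology and homology without specified coefficients are taken with coefficients in $\Z/2$. For a complex variety, we identify \'etale and singular cohomology. For the next three facts we refer to \cite{CTS21} and \cite{AM72}.

\begin{itemize}
\item[(B1)] If $U\subset\A^2_\C$ is open and nonempty, then $\Pic(U)=0$. Hence $H^2(U)=\Br(U)[2]$, and this group injects into $\Br(K_\C)$. For units $a,b$ on $U$, the cup product $(a)\cup(b)$ maps to $(a,b)$.
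\item[(B2)] If $Z\subset\pp^2_\C$ is a smooth curve, then the residue map $\Br(\pp^2_\C\setminus Z)[2]\to H^1(Z)$ is an isomorphism.
\item[(B3)] Consider a conic bundle over $\pp^2_\C$ whose discriminant divisor $Z$ is smooth. The class of its generic fibre lies in $\Br(\pp^2_\C\setminus Z)[2]$. Its residue is the \'etale double cover of $Z$ that parametrises the components of the singular fibres.
\end{itemize}

Finally, we record a standard consequence of equivariant localisation.

\begin{lem}\label{lem:cores}
Let $f_1,f_2\in\R[x,y]$ be nonzero and not simultaneously positive at any point of $\R^2$. Let $U=\A^2_\R\setminus\{f_1f_2=0\}$. Then $(-f_1,-f_2)\in\Br(K)$ is the corestriction of a class in $\Br(U_\C)[2]$.
\end{lem}

\begin{proof}
Let $\alpha=(-f_1)\cup(-f_2)$ in the \'etale cohomology group $H^2(U)$. The double cover $U_\C\to U$ gives exact sequences
\[ H^j(U_\C)\xrightarrow{\ \cores\ }H^j(U)\xrightarrow{\ \cup(-1)\ }H^{j+1}(U). \]
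It is thus enough to show that $\alpha\cup(-1)=0$. Since $U_\C$ is an affine surface, $H^j(U_\C)=0$ for $j\geq3$. So the second map is injective for $j\geq3$, and it suffices to prove that $\alpha\cup(-1)^3=0$.

Let $G$ be the group generated by complex conjugation. The group $H^j(U)$ is the equivariant cohomology group $H^j_G(U(\C))$, and for $j>4$ it restricts isomorphically to $H^j_G(U(\R))$, see \cite{Cox79}. On each connected component of $U(\R)$, one of the functions $-f_1,-f_2$ is positive. Its class in $H^1_G$ of that component is zero. Hence $\alpha$ restricts to zero on $U(\R)$, and the claim follows.
\end{proof}

\section{Small points on conics}\label{sec:conics}

In this section and the next we work over $\C$.

\begin{prop}\label{prop:conic}
There is an absolute constant $c_1$ with the following property. Let $a,b\in\C[x,y]$ be nonzero of degree at most $n$, where $n\geq1$. If the conic $aX_1^2+bX_2^2=X_3^2$ has a $K_\C$-point, then it has one whose coordinates are polynomials of degree at most $c_1n$.
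\end{prop}

The idea is to write the quaternion algebra as the generic endomorphism algebra of a rank two bundle, and to bound the second Chern class of this bundle.

\begin{proof}
Homogenise $a$ and $b$ to forms of even degree at most $n+1$ and remove their square factors. This changes the degrees of solutions by $O(n)$. We may thus assume that $a=a_2a_3$ and $b=a_1a_3$, where the form $h=a_1a_2a_3$ is squarefree. The degrees $d_j=\deg a_j$ have the same parity, and $d=d_1+d_2+d_3\leq2n+2$. We may assume $d>0$. Put $\delta_j=(d-d_j)/2$, and let $Z\subset\pp^2$ be the reduced curve $h=0$.

By assumption, $(a,b)$ is the algebra of $2\times2$ matrices over $K_\C$. Its traceless part has a basis of pairwise anticommuting elements $e_1,e_2,e_3$ such that
\[ e_j^2=a_ka_l/x_0^{2\delta_j},\qquad e_ke_l=\pm i\,(a_j/x_0^{d_j})\,e_j\qquad\text{for }\{j,k,l\}=\{1,2,3\}. \]
Let $\cG=\bigoplus_j\cO(-\delta_j)e_j$, where $\cO(-\delta_j)$ is the sheaf of functions vanishing to order $\delta_j$ along $x_0=0$. As $\delta_k+\delta_l-d_j=\delta_j$, the sheaf $\cO\oplus\cG$ is closed under multiplication. The reflexive hull $\cV$ of $(\cO\oplus\cG)\cdot\cO^2\subset K_\C^2$ is therefore a rank two vector bundle on $\pp^2$ on which $\cG$ acts. Let $\cE$ be the bundle of traceless endomorphisms of $\cV$, so that $\cG\subset\cE$.

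The trace form is unimodular on $\cE$. On $\cG$ it is diagonal, with entries $2a_ka_l$. It follows that the determinant of the inclusion $\cG\subset\cE$ is $h$ up to a constant. It also follows that $\cE$ lies in the dual lattice of $\cG$, and hence in $\cG(Z)\cong\cG(d)$. Thus
\[ \cQ=\cE/\cG\subset\cG(d)|_Z \]
is a subsheaf of rank one on every component of $Z$.

We claim that there is an injection $\cO_Z(1-d)\to\cQ$. Consider the generic point of a component $Z'$ of $\{a_1=0\}$. There, $\cQ$ is generated by an element of $\cE$ of the form $(u_2e_2+u_3e_3)/a_1$, written in local trivialisations, with $u_2,u_3$ regular and not both zero on $Z'$. Its square is regular, so $u_2^2a_3+u_3^2a_2=0$ on $Z'$. Hence $\cQ$ is spanned at this point by a vector $(0,a_2,r)$ with $r^2=-a_2a_3$. The last equation shows that $r$ is a regular section of $\cO(\delta_1)$ on the normalisation of $Z'$. So $(0,a_2,r)$ is a section of the pullback of $\cG(d_2+\delta_2)$, and $d_2+\delta_2\leq d$. Multiplying by a power of a general linear form turns it into a section of the pullback of $\cG(d)$.

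Proceeding in the same way on all components, we get a section of the pullback of $\cG(d)$ to the normalisation of $Z$. A general directional derivative of $h$ lies in the conductor of $Z$ and vanishes on no component. Multiplying by it, we obtain a section of $\cG(2d-1)|_Z$ which generates $\cQ(d-1)$ at all generic points of $Z$. The quotient of $\cG(d)|_Z$ by $\cQ$ is $\cG(Z)/\cE$. This is the cokernel of an injective map of vector bundles on a smooth surface, so it has no nonzero subsheaf with finite support. Our section therefore lies in $\cQ(d-1)$ everywhere. As $Z$ is reduced, this proves the claim.

The cokernel of $\cO_Z(1-d)\to\cQ$ has finite support, and $\chi(\cO(m))\geq0$ for all $m\in\Z$. Hence
\[ \chi(\cE)=\chi(\cG)+\chi(\cQ)\geq\chi(\cO_Z(1-d))=\tfrac12(5d-3d^2). \]
Let $\Delta=4c_2(\cV)-c_1(\cV)^2$. By Riemann--Roch, $\chi(\cE)=3-\Delta$, and so $\Delta\leq3+\frac32d^2$. Twisting $\cV$ changes neither $\cE$ nor $\Delta$, so we may assume that $m=c_1(\cV)$ is $2d$ or $2d+1$. Then
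\[ \chi(\cV)=\left(\tfrac m2+1\right)\left(\tfrac m2+2\right)-\tfrac\Delta4>0 . \]
Since $h^2(\cV)=h^0(\cV(-m-3))\leq h^0(\cV)$, the bundle $\cV$ has a section $s\neq0$.

The map $w\mapsto(s\wedge w)s$ is a nonzero section of $\cE(m)\subset\cG(d+m)$ whose square is zero. Its coordinates are forms $v_1,v_2,v_3$ of degree at most $3d+1$, not all zero, and they satisfy $\sum_jv_j^2a_ka_l=0$. Multiplying by $a_1a_2$ gives
\[ a\,(a_1v_2)^2+b\,(a_2v_1)^2=(i\,a_1a_2v_3)^2, \]
which is a point of the required degree.
\end{proof}

\section{Conic bundles with prescribed discriminant}\label{sec:bundles}

Our aim in this section is Theorem \ref{thm:symbol}. We first treat general smooth ramification curves (Proposition \ref{prop:generic}) and then pass to a limit.

\begin{Def}
A \emph{ternary bundle of weight $e$} is a triple $(\cE,b,\omega)$, where $\cE$ is a rank three vector bundle on $\pp^2$, $b\colon\cE\times\cE\to\cO(e)$ is a symmetric bilinear form of rank at least two at every point, and $\omega$ is a trivialisation of $\bigwedge^3\cE$. Its \emph{discriminant} is the determinant of $b$ with respect to $\omega$, a form of degree $3e$.
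\end{Def}

A symmetric $3\times3$ matrix of forms of degree $e$ depends on about $3e^2$ parameters, while a curve of degree $3e$ depends on about $\frac92e^2$. So for large $e$ we cannot reach a general discriminant with $\cE=\cO^3$. The next lemma identifies the obstruction.

\begin{lem}\label{lem:lift}
Let $(\cE,b,\omega)$ be a ternary bundle of weight $e$ with $H^2(\pp^2,\cE^\vee(-e))=0$. Let $R'\to R$ be a surjection of local Artinian $\C$-algebras with residue field $\C$. Consider a deformation of $(\cE,b,\omega)$ over $R$ and a form $F'$ over $R'$ that lifts its discriminant. Then the deformation lifts to one over $R'$ with discriminant $F'$.
\end{lem}

\begin{proof}
We may assume that the kernel $I$ of $R'\to R$ is annihilated by the maximal ideal of $R'$. Locally on $\pp^2$, the given deformation has a basis with exterior product $\omega$ in which the form is diagonal, with entries $u_1,u_2,u_3$ and with $u_1,u_2$ invertible. Choose lifts $u_1',u_2'$ and put $u_3'=F'/(u_1'u_2')$. This shows that lifts with discriminant $F'$ exist locally.

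Given two local lifts, choose in each a lift of the basis with exterior product $\omega$. The two Gram matrices differ by a symmetric matrix $\epsilon$ with entries in $\cO\otimes I$. Since their determinants agree,
\[ \epsilon_{11}u_2u_3+\epsilon_{22}u_1u_3+\epsilon_{33}u_1u_2=0 . \]
A matrix $1+\gamma$, where $\gamma$ has entries in $\cO\otimes I$, is an isomorphism of the two lifts if and only if $\gamma$ is traceless and
\begin{equation}\label{eq:gamma}
u_j\gamma_{jk}+u_k\gamma_{kj}=\epsilon_{jk}\quad\text{for all }j,k.
\end{equation}
A solution is given by $\gamma_{jk}=\epsilon_{jk}/u_j$ and $\gamma_{kj}=0$ for $j<k$, by $\gamma_{jj}=\epsilon_{jj}/2u_j$ for $j=1,2$, and by $\gamma_{33}=-\gamma_{11}-\gamma_{22}$. So any two lifts are locally isomorphic.

The sheaf of automorphisms of a lift is $\mathfrak{so}(b)\otimes I$, where $\mathfrak{so}(b)$ consists of the traceless endomorphisms of $\cE$ that are skew for $b$. Equation \eqref{eq:gamma} with $\epsilon=0$ shows that
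\[ \textstyle\bigwedge^2\cE\otimes\cO(-e)\to\mathfrak{so}(b),\qquad v\wedge w\mapsto b(v,\cdot)w-b(w,\cdot)v, \]
is an isomorphism. Hence $\mathfrak{so}(b)\cong\cE^\vee(-e)$, and the obstruction to gluing local lifts lies in $H^2(\pp^2,\cE^\vee(-e))\otimes I=0$.
\end{proof}

Fix a general symmetric $3\times3$ matrix $M$ of linear forms. It makes $\cO^3$ a ternary bundle of weight one, and $\det M$ defines a smooth cubic. We modify this bundle along a line.

\begin{lem}\label{lem:neighbour}
There is a ternary bundle $(E,b,\omega)$ of weight one which agrees with $(\cO^3,M)$ outside a line, has discriminant $\det M$, and satisfies $H^0(\pp^2,E)=0$.
\end{lem}

\begin{proof}
Write $b(u,w)=u^TMw$, and let $D=\{s=0\}$ be a general line. The conics $Q_x=\{y: y^TM(x)y=0\}$, $x\in D$, form a pencil with four distinct base points $p_1,\ldots,p_4$. Choose a smooth conic $\Gamma$ through $p_1,p_2,p_3$ that avoids $p_4$ and the vertices of the three singular members. Then $Q_x$ cuts out on $\Gamma$ a divisor $p_1+p_2+p_3+v(x)$, and $x\mapsto v(x)$ is an isomorphism $D\to\Gamma$. We view $v$ as an isotropic line subbundle $\cO_D(-2)\subset\cO_D^3$. By the choice of $\Gamma$, the linear form $b(v,\cdot)$ is nonzero at every point of $D$.

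Let $E_1\subset\cO^3$ be the subsheaf of sections $u$ with $b(v,u)=0$ along $D$. Near a point of $D$, lift a generator of $v$ to a section $\tilde v$ of $\cO^3$, and choose a section $w$ with $b(\tilde v,w)$ invertible. After replacing $\tilde v$ by $\tilde v-\frac{b(\tilde v,\tilde v)}{2b(\tilde v,w)}w$, we have $b(\tilde v,\tilde v)\equiv0\bmod s^2$. Two lifts of the same generator with this property differ by a section of $sE_1$. Hence
\[ E=E_1+\cO\cdot\tilde v/s \]
is a well-defined sheaf on $\pp^2$, equal to $\cO^3$ outside $D$. Near $D$, the form $b$ is unimodular on the span of $\tilde v$ and $w$. If $z$ generates the orthogonal complement of this span, then $\tilde v,w,z$ is a local basis of $\cO^3$ and $\tilde v/s,\,sw,\,z$ is a local basis of $E$. From these bases we read off that $b$ is regular on $E$ and has rank at least two, that $\bigwedge^3E=\bigwedge^3\cO^3$, and that $E\cap\cO^3=E_1$.

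Let $u\in H^0(\pp^2,E)$. Then $su$ is a section of $\cO(1)^3$ whose restriction to $D$ lies in the subbundle $\cO_D(-1)$. This restriction is zero, so $u$ is a constant vector. It lies in $E_1$, which means that $b(v(x),u)=0$ for all $x\in D$. If $v(x)=p_j$ with $j\leq3$, then $Q_x$ is smooth at $p_j$ and tangent to $\Gamma$ there, so $b(v(x),\cdot)=0$ is the tangent line of $\Gamma$ at $p_j$. Three distinct tangents of a smooth conic have no common point. Therefore $u=0$.
\end{proof}

Let $\cS_d$ be the variety of ternary forms of degree $d$ that define smooth curves. For a form $F$, we write $Z_F$ for the curve $F=0$.

\begin{prop}\label{prop:generic}
There is an absolute constant $c_2$ with the following property. For every positive multiple $d$ of $6$ there is a dense Zariski open set $\cS_d^\circ\subset\cS_d$ such that, for $F\in\cS_d^\circ$, every class in $\Br(\pp^2\setminus Z_F)[2]$ is of the form $(a,b)$ with $a,b\in\C[x,y]$ of degree at most $c_2d$.
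\end{prop}

\begin{proof}
Let $E$ be the bundle of Lemma \ref{lem:neighbour}. Fix an integer $k>0$, independent of $d$, such that $E(k)$ is globally generated and $H^1(\pp^2,E(k-j))=0$ for $j=0,1,2$.

Write $d=3e$. Let $\varphi\colon\pp^2\to\pp^2$ be the map $(x_0^e:x_1^e:x_2^e)$ followed by a general projective transformation. By Kleiman's transversality theorem, $F_0=\varphi^*\det M$ lies in $\cS_d$. Then $\cE=\varphi^*E$ is a ternary bundle of weight $e$ with discriminant $F_0$. Splitting into monomials shows that $\varphi_*\cO$ is a direct sum of copies of $\cO$, $\cO(-1)$ and $\cO(-2)$. By the projection formula, $H^2(\pp^2,\cE^\vee(-e))$ is a direct sum of spaces
\[ H^2(\pp^2,E^\vee(-1-j))\cong H^0(\pp^2,E(j-2))^\vee,\qquad j=0,1,2, \]
and these vanish by Lemma \ref{lem:neighbour}. In the same way, $H^1(\pp^2,\cE(ke))=0$. Moreover, there is a surjection $\cO(-ke)^N\to\cE$ for some $N$.

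The generic conic of $\cE$ is the generic fibre of the first projection of the threefold
\[ Y=\{(x,y): y^TM(\varphi(x))y=0\}\subset\pp^2\times\pp^2 . \]
This threefold is an ample divisor, and it is smooth because $Z_{F_0}$ is smooth. By the Lefschetz theorem, $\Pic(Y)$ is generated by the two hyperplane classes. So every divisor has even degree on the generic fibre, and the generic conic has no rational point. By (B2) and (B3), the associated double cover $\eta_0\in H^1(Z_{F_0})$ is nonzero.

Let $T$ be the scheme that parametrises ternary bundles $(\cE_t,b_t,\omega_t)$ of weight $e$, with discriminant in $\cS_d$ and with the Hilbert polynomial of $\cE$, together with a surjection $\cO(-ke)^N\to\cE_t$. It is of finite type, being an open subset of an affine scheme over an open subset of a Quot scheme. Let $t_0\in T$ be the point given by $\cE$. The discriminant morphism $T\to\cS_d$ is smooth at $t_0$ by the infinitesimal criterion: Lemma \ref{lem:lift} lifts the ternary bundle, and the $N$ generating sections lift because $H^1(\pp^2,\cE(ke))=0$.

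The pairs $(F,\eta)$ with $F\in\cS_d$ and $\eta\in H^1(Z_F)$ form a finite \'etale cover of $\cS_d$. Let $\cR$ be the open and closed part where $\eta\neq0$. For even $d\geq4$, the monodromy group of the family of smooth plane curves of degree $d$ is the full symplectic group of $H^1(Z_F,\Z)$ \cite{Bea86}. This group is transitive on the nonzero classes modulo two, so $\cR$ is irreducible. The double covers in (B3) fit into a family over $T$. They define a morphism from a neighbourhood of $t_0$ to $\cR$, which is smooth at $t_0$. Its image thus contains a dense open subset of $\cR$. The complement of this subset maps to a proper closed subset of $\cS_d$, and we let $\cS_d^\circ$ be the complement of the latter.

Let $F\in\cS_d^\circ$ and $\beta\in\Br(\pp^2\setminus Z_F)[2]$. If $\beta=0$, then $\beta=(1,1)$. Otherwise, by (B2) and (B3), $\beta$ is the class of the generic conic of $\cE_t$ for some $t\in T$. Take three general sections of the globally generated bundle $\cE_t(ke)$. Their Gram matrix has entries of degree $(2k+1)e$, and its leading principal minors $\Delta_1,\Delta_2,\Delta_3$ are nonzero. After setting $x_0=1$, the generic conic is defined by $\langle\Delta_1,\Delta_1\Delta_2,\Delta_2\Delta_3\rangle$. Hence $\beta=(-\Delta_2,-\Delta_1\Delta_3)$, and both entries have degree at most $4(2k+1)e$.
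\end{proof}

To reach arbitrary curves, we show that cohomology classes on the complement of a reduced curve extend to the complement of a nearby smooth curve.

\begin{lem}\label{lem:extend}
Let $Z\subset\pp^2$ be a reduced curve whose degree $d$ is a multiple of $6$, and let $\beta\in H^2(\pp^2\setminus Z)$. For every compact set $W\subset\pp^2\setminus Z$, there are $F\in\cS_d^\circ$ with $Z_F\cap W=\emptyset$ and $\beta'\in H^2(\pp^2\setminus Z_F)$ with $\beta'|_W=\beta|_W$.
\end{lem}

\begin{proof}
Let $H$ be an equation of $Z$. We may enlarge $W$ to the set $\{|H(x)|\geq\varepsilon\|x\|^d\}$ for a small $\varepsilon>0$. Then $W$ is a compact manifold with boundary, and the inclusion of $Z$ in $V=\pp^2\setminus W$ is a homotopy equivalence.

Let $H'$ be a general form of degree $d$, and let $Z_t$ be the curve $H+tH'=0$. Choose a small disc $\Omega$ around $0$ such that $Z_t\subset V$ for all $t\in\Omega$, and $H+tH'\in\cS_d^\circ$ for all nonzero $t\in\Omega$. The total space $\cZ\subset\pp^2\times\Omega$ of this family is smooth, since $H'$ does not vanish at the singular points of $Z$. So $H_1(\cZ\setminus Z)\to H_1(\cZ)$ is surjective.

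Fix $t\neq0$ in $\Omega$. The space $\cZ\setminus Z$ is a fibre bundle over the punctured disc with connected fibre $Z_t$. Its first homology is generated by $H_1(Z_t)$ and the boundary of a small disc that meets $Z$ transversally at a smooth point. This boundary is trivial in $\cZ$. Hence $H_1(Z_t)\to H_1(\cZ)$ is surjective. The map $H_1(\cZ)\to H_1(V)$ is surjective as well, because $\cZ$ contains $Z$. As $Z_t$ and $V$ are connected, we get $H_1(V,Z_t)=0$.

The exact sequence of the triple now shows that $H_2(\pp^2,Z_t)\to H_2(\pp^2,V)$ is surjective. By Lefschetz duality, this map is the restriction $H^2(\pp^2\setminus Z_t)\to H^2(W)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:symbol}]
After removing at most five more lines, we may assume that $U=\pp^2\setminus Z$, where $Z$ is a reduced curve that contains the line at infinity and whose degree $d'\leq d+6$ is a multiple of $6$. Let $\beta\in\Br(U)[2]=H^2(U)$. Choose compact sets $W_1\subset W_2\subset\cdots$ whose interiors cover $U$. Lemma \ref{lem:extend} gives curves $Z_n$ with equations in $\cS_{d'}^\circ$ and classes $\beta_n\in H^2(\pp^2\setminus Z_n)$ that agree with $\beta$ on $W_n$. By Proposition \ref{prop:generic}, the image of $\beta_n$ in $\Br(K_\C)$ is $(a_n,b_n)$ for some polynomials of degree at most $c_2d'$. By (B1),
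\[ \beta_n=(a_n)\cup(b_n)\quad\text{on }\A^2\setminus(Z_n\cup\{a_nb_n=0\}). \]

Nonzero constants are squares, so we may scale $a_n$ and $b_n$ to have norm one. Passing to a subsequence, we may assume that they converge to nonzero polynomials $a$ and $b$ of degree at most $c_2d'$. Let $U'=U\setminus\{ab=0\}$, and let $W\subset U'$ be a compact deformation retract. For large $n$, we have $W\subset W_n$, and the functions $a_n/a$ and $b_n/b$ are close to $1$ on $W$. In particular, they have continuous square roots there. Therefore
\[ \beta|_W=\beta_n|_W=\big((a_n)\cup(b_n)\big)|_W=\big((a)\cup(b)\big)|_W . \]
It follows that $\beta=(a)\cup(b)$ in $H^2(U')$, so $\beta=(a,b)$ in $\Br(K_\C)$. We can take $c_0=7c_2$.
\end{proof}

\section{Orderings of fields of functions of linear degree}\label{sec:orderings}

Fix a sequence $(d_\nu)_{\nu\geq1}$ of positive integers and a nonprincipal ultrafilter on the set of indices. We say that a statement holds for \emph{almost all} $\nu$ if it holds on a member of the ultrafilter.

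\begin{Def}
We denote by $\KK$ the set of sequences $r=(r_\nu)$ in $K$ for which $\deg(r_\nu)/d_\nu$ is bounded, where two sequences are identified if they agree for almost all $\nu$.
\end{Def}

This is a subfield of an ultrapower of $K$, and it contains $K$. In particular, it is formally real. The field $\KK(i)$ is obtained from $K_\C$ by the same construction. A quadratic form or a finite-dimensional algebra $A$ over $\KK$ has \emph{components} $A_\nu$ over $K$, defined for almost all $\nu$. An isomorphism over $\KK$ induces isomorphisms of almost all components, given by matrices of degree $O(d_\nu)$. The same applies to $\KK(i)$ and $K_\C$.

The usual argument of Tsen and Lang carries over to this setting.

\begin{lem}\label{lem:C2}
The field $\KK(i)$ is $C_2$.
\end{lem}

\begin{proof}
Consider a form of degree $\delta$ in $n>\delta^2$ variables whose coefficients lie in $\C[x,y]$ and have degree at most $l$, where $l\geq1$. Substitute polynomials of degree at most $m$ for the variables. This gives $\binom{\delta m+l+2}{2}$ homogeneous equations in $n\binom{m+2}{2}$ complex unknowns. There are more unknowns than equations once $m/l$ exceeds a constant that depends only on $n$ and $\delta$. So there is a nontrivial zero of degree $O(l)$. Given a form over $\KK(i)$, we clear denominators and apply this to its components.
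\end{proof}

\begin{prop}\label{prop:brauer}
Let $A$ be a tensor product of quaternion algebras over $\KK$. If $A_\nu$ is split for almost all $\nu$, then $A$ is split.
\end{prop}

\begin{proof}
By Lemma \ref{lem:C2} and (Q1), the algebra $A\otimes\KK(i)$ is a matrix algebra over a quaternion algebra $(a,b)$. Multiplying by squares, we may assume that all $a_\nu$ and $b_\nu$ are polynomials. For almost all $\nu$, the algebra $(a_\nu,b_\nu)$ is split over $K_\C$. By Proposition \ref{prop:conic}, its conic has a point of degree $O(d_\nu)$. Hence $A\otimes\KK(i)$ is split.

It follows that the class of $A$ is $(-1,g)$ for some $g\in\KK^\times$, and again we may take the $g_\nu$ to be polynomials. For almost all $\nu$, the algebra $(-1,g_\nu)$ is split, so $g_\nu$ is a norm from $K_\C$. By unique factorisation, $g_\nu=h_\nu\overline{h_\nu}$ for some $h_\nu\in\C[x,y]$, whose degree is half that of $g_\nu$. Thus $g$ is a norm from $\KK(i)$, and $A$ is split.
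\end{proof}

The next proposition says that every sign pattern realised by an ordering of $\KK$ is already realised by orderings of $K$. This is where Theorem \ref{thm:symbol} enters.

\begin{prop}\label{prop:order}
Let $f_1,\ldots,f_s\in\KK^\times$ be positive for an ordering $P$ of $\KK$. Then, for almost all $\nu$, there is an ordering of $K$ for which $f_{1,\nu},\ldots,f_{s,\nu}$ are positive.
\end{prop}

\begin{proof}
Suppose first that $s\geq3$. The form $\pf{f_1,f_2,f_3}$ is positive definite at $P$, hence anisotropic. It is isotropic over $\KK(i)$ by Lemma \ref{lem:C2}. By (Q2), it is isometric to some $\pf{1,g_1,g_2}$, and then $g_1$ and $g_2$ are positive for $P$. The two forms have isometric components for almost all $\nu$. So an ordering of $K$ that makes $g_{1,\nu}$ and $g_{2,\nu}$ positive does the same for $f_{1,\nu}$, $f_{2,\nu}$ and $f_{3,\nu}$. We can therefore replace $f_1,f_2,f_3$ by $g_1,g_2$. By induction, and by repeating $f_1$ if $s=1$, we may assume that $s=2$. We may also assume that all components are polynomials.

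Suppose that the conclusion fails. Then, for almost all $\nu$, there is no point of $\R^2$ at which $f_{1,\nu}$ and $f_{2,\nu}$ are both positive. By Lemma \ref{lem:cores},
\[ (-f_{1,\nu},-f_{2,\nu})=\cores\beta_\nu \]
for a class $\beta_\nu\in\Br(U_\nu)[2]$, where $U_\nu=\A^2_\C\setminus\{f_{1,\nu}f_{2,\nu}=0\}$. By Theorem \ref{thm:symbol}, we have $\beta_\nu=(a_\nu,b_\nu)$ with $a_\nu$ and $b_\nu$ of degree $O(d_\nu)$. These sequences define a quaternion algebra $H=(a,b)$ over $\KK(i)$. By (Q5),
\[ A=(-f_1,-f_2)\otimes_\KK\cores H \]
is a tensor product of quaternion algebras. The description in (Q5) also shows that the components of $\cores H$ are the algebras $\cores H_\nu$. So almost all components of $A$ are split, and $A$ is split by Proposition \ref{prop:brauer}.

Let $R$ be the real closure of $\KK$ at $P$. The field $R(i)$ is algebraically closed, so $(\cores H)\otimes R=\cores(H\otimes R(i))$ is split. On the other hand, $(-f_1,-f_2)\otimes R$ is the division algebra $(-1,-1)$. Hence $A\otimes R$ is not split, a contradiction.
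\end{proof}

\begin{cor}\label{cor:sign}
Let $\psi$ be a quadratic form over $\KK$. Suppose that, for almost all $\nu$, the form $\psi_\nu$ has signature zero at every ordering of $K$. Then $\psi$ has signature zero at every ordering of $\KK$.
\end{cor}

\begin{proof}
Given an ordering of $\KK$, write $\psi\cong\langle\pm f_1,\ldots,\pm f_s\rangle$ with all $f_j$ positive, and apply Proposition \ref{prop:order}.
\end{proof}

\section{Sums of squares and isometries}\label{sec:proofs}

We now prove the results on real functions stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:surf}]
The function field $L$ of $X$ is formally real, because $X$ has a smooth real point. By Noether normalisation, there are linear functions $x,y$ on $\A^N$ such that $L$ is a finite extension of $K=\R(x,y)$. Fix a basis $w_1,\ldots,w_r$ of $L$ over $K$ that consists of polynomial functions. In this basis, multiplication by each coordinate of $\A^N$ is given by a fixed matrix over $K$. Using a common denominator for these matrices, we see that a polynomial of degree at most $d$ has coordinates of degree $O(d)$ in the basis $w_1,\ldots,w_r$.

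Suppose that the theorem fails for $X$. Then for every $\nu$ there are an integer $d_\nu\geq1$ and a polynomial $f_\nu$ of degree at most $d_\nu$, nonnegative on $X(\R)$, which has no representation of the stated kind of degree at most $\nu d_\nu$. In particular, $f_\nu\neq0$ in $L$. Form the field $\KK$ with this sequence $(d_\nu)$, and put $\LL=\KK\otimes_KL$. This is a finite-dimensional $\KK$-algebra that embeds in an ultrapower of $L$, so it is a formally real field. By the previous paragraph, $f=(f_\nu)$ is an element of $\LL^\times$.

By (Q4), the signature of $\psi=\Tr_{\LL/\KK}\langle1,-f\rangle$ at an ordering of $\KK$ is twice the number of its extensions to $\LL$ for which $f$ is negative. The same formula holds for the components $\psi_\nu=\Tr_{L/K}\langle1,-f_\nu\rangle$. By the Artin--Lang theorem \cite[\S4.1]{BCR98}, $f_\nu$ is positive for every ordering of $L$. So all signatures of $\psi_\nu$ vanish. By Corollary \ref{cor:sign}, all signatures of $\psi$ vanish. Thus $f$ is totally positive in $\LL$.

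The field $\LL(i)$ is a finite extension of $\KK(i)$, so it is $C_2$ by Lemma \ref{lem:C2}. By (Q3), $f$ is a sum of four squares in $\LL$. Hence, for almost all $\nu$, the function $f_\nu$ is a sum of four squares of elements of $L$ whose coordinates have degree $O(d_\nu)$. Clearing the $4r$ denominators gives a representation of the stated kind of degree $O(d_\nu)$. For large $\nu$, this contradicts the choice of $f_\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:four}]
We may assume that $f\neq0$ and $d>0$, so that $d$ is even. Theorem \ref{thm:surf} for $X=\A^2$ gives an identity $q^2f(1,x,y)=\sum_{j=1}^4p_j^2$ with $q\neq0$ and $\deg q\leq c(\A^2)d$. Leading forms cannot cancel in a sum of real squares, so $\deg p_j\leq\deg q+d/2$. Homogenising the identity gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:isom}]
Suppose that the theorem fails for some $n$. Then there are isometric forms $A_\nu$ and $B_\nu$ of rank $n$ and degree at most $d_\nu$ that admit no isometry of degree at most $\nu d_\nu$. They define quadratic forms $A$ and $B$ over $\KK$, and we compare their invariants.

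Each quotient $\det A_\nu/\det B_\nu$ is a square in $K$, and taking a square root does not increase the degree. So $A$ and $B$ have the same determinant modulo squares in $\KK$. The difference of their Hasse invariants is the class of a tensor product of quaternion algebras, almost all of whose components are split. It vanishes by Proposition \ref{prop:brauer}. By Corollary \ref{cor:sign}, applied to $A\perp-B$, the two forms have the same signature at every ordering of $\KK$.

By Lemma \ref{lem:C2} and (Q3), the forms $A$ and $B$ are isometric over $\KK$. This gives isometries between $A_\nu$ and $B_\nu$ of degree $O(d_\nu)$ for almost all $\nu$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pos}]
Let $\psi=\pf{1,1,g_1,\ldots,g_s}$. By the Artin--Lang theorem, $f$ is positive for every ordering of $K$ that makes all the $g_j$ positive. So $\psi\otimes\langle1,-f\rangle$ has signature zero at every ordering. By Pfister's local-global principle \cite[Ch.~VIII, \S3]{Lam05}, its class in the Witt ring is torsion. This class lies in $I^3K$, so it is zero by (Q3). Hence $\psi\cong f\psi$.

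These two diagonal forms have rank $2^{s+2}$ and degree at most $(s+1)d$. By Theorem \ref{thm:isom}, there is an isometry between them of degree at most $c(2^{s+2})(s+1)d$. Its first column is a vector at which $\psi$ takes the value $f$. This is the required representation.
\end{proof}

Our argument is specific to surfaces. The reduction to two functions in Proposition \ref{prop:order} and the vanishing of $H^3(U_\C)$ in Lemma \ref{lem:cores} both use that the dimension is two. We end with the corresponding problem in more variables.

\begin{qu}
Let $n\geq3$. Is every nonnegative polynomial of degree $d$ in $n$ variables a sum of $2^n$ squares of rational functions whose degree is at most a constant, depending only on $n$, times $d$?
\end{qu}

\end{document}
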